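\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\X}{\mathcal{X}}

\title[Kazhdan constants and semicomputable numbers]
{Kazhdan constants of hyperbolic groups and semicomputable numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which real numbers are Kazhdan constants of infinite finitely presented groups:
they are exactly the lower semicomputable numbers in $[0,\sqrt2)$.
The spectral gaps of the normalized Laplacians of such groups are exactly the lower
semicomputable numbers in $[0,1)$. All these values are attained by torsion-free hyperbolic groups.
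In particular, the Kazhdan constant of a hyperbolic group with property (T) can be transcendental,
and it can even be a non-computable number.
\end{abstract}

\maketitle

\section{Introduction}
D.~Kazhdan's \textit{property} $(\mathrm{T})$, which dates from 1967, is measured by two numerical
invariants. For a nontrivial group $G$ with a finite symmetric generating set $S$, the
\textit{Kazhdan constant} and the \textit{spectral gap} are
\[
\kappa(G,S)=\inf_{\pi,\xi}\max_{s\in S}\|\pi(s)\xi-\xi\|,\qquad
\lambda(G,S)=\inf_{\pi,\xi}\frac{1}{2|S|}\sum_{s\in S}\|\pi(s)\xi-\xi\|^2 .
\]
Here $\pi$ runs over the unitary representations without nonzero invariant vectors, and $\xi$ over
their unit vectors. Each of these numbers is positive precisely when $G$ has property $(\mathrm{T})$.
Our general reference is the book \cite{BHV}.

The problem of computing Kazhdan constants goes back to J.-P.~Serre and to P.~de~la~Harpe and
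A.~Valette \cite{HV}; see the introduction of Y.~Shalom's paper \cite{Shalom}, where explicit
bounds for lattices are given. Exact values are known for few infinite groups.
D.~Cartwright, W.~M\l otkowski and T.~Steger \cite{CMS} found them for $\tilde A_2$-groups, and
these values are algebraic. A general method became available when N.~Ozawa \cite{Ozawa}
characterized property $(\mathrm{T})$ by a sum of squares identity in the group algebra.
Semidefinite programming has since been used to certify lower bounds for $\lambda$ and $\kappa$
from a finite presentation \cite{NT}, \cite{FK}, \cite{KN}. The method does not tell how far such a
bound is from the true value. This leaves the question of whether the Kazhdan constant of a finitely
presented group is always a computable number. To our knowledge, it was not even known whether
it must be algebraic.

Similar questions have been studied for other spectral quantities. T.~Fritz, T.~Netzer and A.~Thom
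\cite{FNT} proved that norms in the full group $\mathrm{C}^*$-algebra of a finitely presented group
can be approximated from above by an algorithm, and that they are computable if this algebra is
residually finite-dimensional. For the spectral radius of the simple random walk,
transcendental values were found by M.~Kassabov and I.~Pak \cite{KP} among finitely generated groups,
and by C.~Bodart and D.~Osin \cite{BO} among finitely presented groups. The latter paper also contains
non-computable values, for groups with unsolvable word problem. I.~Goldbring \cite{Goldbring} recently
gave a finitely presented group with solvable word problem whose reduced norm is not computable.
For hyperbolic groups, on the other hand, the rapid decay property makes the reduced norm computable
(see \cite{Goldbring}).

We answer the question above by describing all possible values. Recall that a real number is
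\textit{lower semicomputable} if it is the supremum of a computable sequence of rational numbers.

\begin{theorem}\label{theorem:main}
For a real number $c$, the following four conditions are equivalent.
\begin{enumerate}
\item\label{cond:lsc} The number $c$ is lower semicomputable and $0\le c<1$.
\item\label{cond:gap} One has $c=\lambda(G,S)$ for some infinite finitely presented group $G$ and some
finite symmetric generating set $S$.
\item\label{cond:kazhdan} One has $c=\kappa(G,S)^2/2$ for some infinite finitely presented group $G$ and some
finite symmetric generating set $S$.
\item\label{cond:hyp} There are a torsion-free non-elementary hyperbolic group $G$ and a finite symmetric
generating set $S$ such that $\lambda(G,S)=\kappa(G,S)^2/2=c$.
\end{enumerate}
\end{theorem}

If $W\subset\{1,2,\ldots\}$ is computably enumerable and not decidable, then $\sum_{n\in W}2^{-n}$ is lower
semicomputable and not computable. Thus we obtain the following.

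\begin{corollary}\label{corollary:main}
The Kazhdan constants of infinite hyperbolic groups are exactly the lower semicomputable numbers in
$[0,\sqrt2)$. In particular, there is a hyperbolic group with a generating set whose Kazhdan constant is
$\pi/4$, and there is one for which neither $\kappa(G,S)$ nor $\lambda(G,S)$ is computable.
\end{corollary}

Higman's embedding theorem is the usual way to pass from recursive to finite presentations, but it gives
no control of Kazhdan constants: these depend on all unitary representations of the larger group.
We construct instead a finitely presented group $Q$ with a Kazhdan subgroup $H$, for which all matrix
coefficients of $H$-fixed vectors can be described. In representations without $Q$-fixed vectors, they
are dominated by averages of explicit functions $\psi_t$. The parameter $t$ ranges over an effectively
closed subset of $[0,1]$, which we can prescribe by finitely many relations.

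The implications $(\ref{cond:hyp})\Rightarrow(\ref{cond:gap})$ and
$(\ref{cond:hyp})\Rightarrow(\ref{cond:kazhdan})$ are trivial. Section~\ref{section:lsc} shows that each of
$(\ref{cond:gap})$ and $(\ref{cond:kazhdan})$ implies $(\ref{cond:lsc})$. The main part,
$(\ref{cond:lsc})\Rightarrow(\ref{cond:hyp})$, takes three sections. We build $Q$ in
Section~\ref{section:group}, compute the spectral gap of a probability measure on it in
Section~\ref{section:gap}, and pass to generating sets of hyperbolic groups in
Section~\ref{section:hyperbolic}.

\section{Preliminaries}

\subsection{Averaging operators}
All group representations on Hilbert spaces are unitary. Probability measures on groups are finitely
supported and are viewed as elements of the group algebra. Such a measure is \textit{rational} if all its
values are. We write $\mu_A$ for the uniform measure on a finite set $A$. For a probability measure $\mu$ on
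$G$, put
\[
\rho(G,\mu)=\sup_\pi\|\pi(\mu)\|,
\]
where $\pi$ has no nonzero invariant vectors. If $\mu$ is symmetric, we also put
\[
\lambda(G,\mu)=\inf_{\pi,\xi}\bigl(1-\langle\pi(\mu)\xi,\xi\rangle\bigr),
\]
with $\pi$ as before and $\|\xi\|=1$. Then $\lambda(G,S)=\lambda(G,\mu_S)$, and
\begin{equation}\label{eq:basic}
1-\rho(G,\mu_S)\le\lambda(G,S)\le\kappa(G,S)^2/2 .
\end{equation}

\begin{lemma}\label{lemma:averaging}
Let $\mu$ be a probability measure on a nontrivial group $G$, with support $A$. Then $\rho(G,\mu)<1$ if and
only if $G$ has property $(\mathrm{T})$ and $A^{-1}A$ generates $G$.
\end{lemma}

\begin{proof}
The measure $\mu^*\mu$ is symmetric, has support $A^{-1}A$, and satisfies
$\lambda(G,\mu^*\mu)=1-\rho(G,\mu)^2$. If $A^{-1}A$ generates $G$, positivity of this number is property
$(\mathrm{T})$. If it generates a proper subgroup $G_0$, then the component of
$\delta_{G_0}\in\ell_2(G/G_0)$ orthogonal to the invariant vectors is nonzero and $G_0$-fixed. In that case
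$\lambda(G,\mu^*\mu)=0$.
\end{proof}

\subsection{Sums of squares}
We denote the full group $\mathrm{C}^*$-algebra by $\mathrm{C}^*(G)$. The following is a special case of
K.~Schm\"udgen's Positivstellensatz \cite{Schmudgen}; see also the proof of Lemma~2.1 in \cite{FNT}.

\begin{proposition}\label{proposition:sos}
If $a\in\mathbb{C}[G]$ is positive in $\mathrm{C}^*(G)$ and $\epsilon>0$, then
$a+\epsilon=\sum_i a_i^*a_i$ for finitely many $a_i\in\mathbb{C}[G]$.
\end{proposition}

\subsection{Computability}
We abbreviate `computably enumerable' to c.e. A subset of $[0,1]$ is \textit{effectively closed} if it is
obtained by removing a c.e.\ family of open intervals with rational endpoints. Given a Cantor space with a
computable list of its clopen sets, a closed subset $\Omega$ is \textit{effectively closed} if the family of clopen
sets disjoint from $\Omega$ is c.e.

We need the Davis--Putnam--Robinson--Matiyasevich theorem, applied to a universal c.e.\ set.

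\begin{theorem}[See \cite{Matiyasevich}]\label{theorem:dprm}
For every $m$ there are $k$ and an integer polynomial $P(y,a,w)$ in $y\in\Z^m$, $a\in\Z$, $w\in\Z^k$ with the
following property. Every c.e.\ subset of $\Z^m$ equals $\{y\mid \exists w\in\Z^k,\ P(y,a,w)=0\}$ for some
$a\in\Z$.
\end{theorem}

\subsection{Steinberg groups}
Rings are associative and unital, and $[g,h]=ghg^{-1}h^{-1}$. The \textit{Steinberg group} $\St_4(R)$ has
generators $x_{ij}(r)$, for distinct $i,j\in\{1,2,3,4\}$ and $r\in R$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\ne l),\\
[x_{ij}(r),x_{lm}(s)]=1\quad(j\neq l,\ i\neq m).
\end{gather*}
For a left $R$-module $M$, it acts on $M^4$ by elementary matrices.

\begin{theorem}\label{theorem:steinberg}
Let $R$ be a ring.
\begin{itemize}
\item $($Ershov--Jaikin-Zapirain, Theorem~$6.2$ in \cite{EJ}$)$ If $R$ is finitely generated, then $\St_4(R)$ has
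property $(\mathrm{T})$.
\item $($Krsti\'c--McCool \cite{KM}$)$ If $R$ is finitely presented, then so is $\St_4(R)$.
\end{itemize}
\end{theorem}

The affine version of the second statement follows by the usual commutator calculus.

\begin{lemma}\label{lemma:affine}
If $R$ is a finitely presented ring, then $R^4\rtimes\St_4(R)$ is finitely presented.
\end{lemma}

\begin{proof}
Let $W_l$ be the subgroup generated by all $x_{ij}(r)$ with $j\ne l$. It is finitely generated: by the
relations, it suffices to let $r$ run over $1$ and a finite generating set of $R$. So we obtain a finitely presented
group $E$ by adjoining to $\St_4(R)$ generators $v_1,\ldots,v_4$ and relations
\[
[v_i,v_j]=1,\qquad [W_l,v_l]=1,\qquad [x_{ij}(1),v_j]=v_i .
\]
Sending the $v_i$ to the standard basis defines a homomorphism $E\to R^4\rtimes\St_4(R)$. We construct its inverse.

Let $i,j,l$ be distinct, and put $f=x_{ij}(r)$, $g=x_{jl}(s)$, $h=x_{il}(rs)$. Since $f$ commutes with $v_l$,
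\begin{equation}\label{eq:commutator}
f[g,v_l]f^{-1}=[hg,v_l]=h[g,v_l]h^{-1}[h,v_l].
\end{equation}
For $s=1$ we have $[g,v_l]=v_j$, which commutes with $h$ and $v_l$. Then \eqref{eq:commutator} gives
$[x_{ij}(r),v_j]=[x_{il}(r),v_l]$. Hence $v_i(r):=[x_{ij}(r),v_j]$ does not depend on $j\neq i$.

Choosing $j\notin\{i,l,m\}$, we see that $x_{lm}(s)$ commutes with $v_i(r)$ whenever $m\ne i$. Using two
distinct auxiliary indices outside $\{i,i'\}$, we see that $v_i(r)$ commutes with $v_{i'}(s)$. Expanding
$[x_{ij}(r)x_{ij}(s),v_j]$ now gives $v_i(r+s)=v_i(r)v_i(s)$. Finally, \eqref{eq:commutator} reads
$x_{ij}(r)v_j(s)x_{ij}(r)^{-1}=v_j(s)v_i(rs)$. Therefore $(r_i)_i\mapsto\prod_i v_i(r_i)$ and the identity of
$\St_4(R)$ define the inverse homomorphism.
\end{proof}

\section{From finite presentations to semicomputable numbers}\label{section:lsc}

Let $G$ be infinite and finitely presented, with a finite symmetric generating set $S$. We show that
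$\lambda(G,S)$ and $\kappa(G,S)^2/2$ satisfy condition $(\ref{cond:lsc})$ of Theorem~\ref{theorem:main}.
The argument is a routine use of sum of squares certificates for $\Delta^2-\nu\Delta+\epsilon$, each of which
involves only finitely many relations; compare \cite{Ozawa}, Section~3 in \cite{MOSS}, and \cite{FNT}.

An everywhere positive unit vector in $\ell_2(G)$ shows that $\kappa(G,S)<\sqrt2$. By \eqref{eq:basic}, both
numbers lie in $[0,1)$. They vanish unless $G$ has property $(\mathrm{T})$, so we may fix a rational number
$c_0$ with $0<c_0\le\lambda(G,S)$.

Let $\mu$ be a symmetric rational probability measure with support $S$, and put $\Delta=1-\mu$. The least
nonzero point of the spectrum of $\Delta$ in $\mathrm{C}^*(G)$ is $\lambda(G,\mu)$, and it is at least
$c_\mu:=c_0|S|\min_{s\in S}\mu(s)$. For positive rational numbers $\nu$ and $\epsilon$, call $(\mu,\nu,\epsilon)$
\textit{certified} if
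\[
\Bigl\|\Delta^2-\nu\Delta-\sum_i a_i^*a_i\Bigr\|_{\ell_1(G)}<\epsilon
\]
for some finitely many $a_i\in\mathbb{Q}(\sqrt{-1})[G]$. The certified triples form a c.e.\ set. Indeed, we may
write the element above as a combination of words, and merge terms as equalities between words are
enumerated. This gives upper bounds for the norm which are eventually exact.

If the triple is certified, then $t^2-\nu t\ge-\epsilon$ on the spectrum of $\Delta$, and hence
$\lambda(G,\mu)\ge\nu-\epsilon/c_\mu$. Conversely, if $\nu\le\lambda(G,\mu)$, then $\Delta^2-\nu\Delta$ is positive.
Proposition~\ref{proposition:sos} with $\epsilon/2$, followed by rational approximation, shows that the triple is
certified for every $\epsilon$. Thus $\lambda(G,\mu)$ is lower semicomputable, uniformly in $\mu$. This applies in
particular to $\mu_S$.

The vectors $(1-\mathrm{Re}\langle\pi(s)\xi,\xi\rangle)_{s\in S}$, with $\pi$ and $\xi$ as in the definition of
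$\kappa$, form a bounded subset of $\mathbb{R}^S$. It is convex, as one sees by taking direct sums. The minimax
theorem gives
\[
\kappa(G,S)^2/2=\sup_\mu\lambda(G,\mu),
\]
where $\mu$ runs over the symmetric probability measures on $S$. By continuity, it suffices to use rational $\mu$
with full support. Hence $\kappa(G,S)^2/2$ is lower semicomputable as well.
\qed

\section{From effectively closed sets to finitely presented groups}\label{section:group}

In this section we attach a finitely presented group to every nonempty effectively closed invariant subset of a
certain Cantor system. Diophantine equations play the same r\^ole as in Valiev's proof of Higman's theorem
(Section~IV.7 in \cite{LS}). An embedding theorem for rings is due to V.~Belyaev \cite{Belyaev}. We need more than
an embedding, namely an explicit description of a module over the finitely presented ring.

\subsection{A Cantor system}
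Let $\Gamma=\SL_3(\Z)$. It is perfect, finitely presented, and has property $(\mathrm{T})$. Let
$K=\Z_2^3\setminus2\Z_2^3$, where $\Z_2$ is the ring of $2$-adic integers. The group $\Gamma$ acts on
\[
\X=K\times\{0,1\}^\Gamma\qquad\text{by}\qquad\gamma(z,\omega)=(\gamma z,\omega(\gamma^{-1}\,\cdot\,)).
\]
Fix a computable list $(C_j)_{j\in\Z}$ of the clopen subsets of $\X$, given as finite unions of cylinders, with
$C_0=\{(z,\omega)\mid\omega(1)=1\}$.

Put $Y=\mathrm{Mat}_3(\Z)\times\Z\cong\Z^{10}$, with the linear action $\gamma(A,j)=(\gamma A,j)$. For $y=(A,j)$, let
$\beta_y\colon\X\to\F$ be the indicator function of $AC_j$ if $A\in\Gamma$, and zero otherwise. Every element of
$C(\X,\F)$ is some $\beta_y$, and $\beta_{\gamma y}(x)=\beta_y(\gamma^{-1}x)$.

\subsection{The rings $R_0$ and $R_1$}
Take $P$ and $k$ from Theorem~\ref{theorem:dprm} for $Y^3\cong\Z^{30}$. Consider the lattice
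\[
\Lambda=Y^3\times\Z\times\Z^k\times\Z,\qquad\text{with points }n=(y_1,y_2,y_3,a,w,q).
\]
Let $Y_i\subset\Lambda$ be the $i$-th copy of $Y$, and let $D=\{(y,y,y,0,0,0)\mid y\in Y\}$. The group $\Gamma$ acts
on $\Lambda$ through its diagonal action on $Y^3$. Let $V$ be the $\F$-vector space with basis
$(\delta_n)_{n\in\Lambda}$. We regard permutations of $\Lambda$ as operators on $V$, and write $[A]$ for the
coordinate projection onto a subset $A\subset\Lambda$. We shall use the seven projections
\begin{gather*}
e=[\{0\}],\qquad e_i=[Y_i]\quad(i=1,2,3),\qquad d=[D],\\
e_P=[P=0,\ q=0],\qquad e_*=[a=0,\ q=0].
\end{gather*}
Each has the form $[f=0,\ q=0]$ for an integer polynomial $f$ in the coordinates other than $q$; for the first five,
take a sum of squares. Let $\phi_f$ be the permutation of $\Lambda$ which adds $f$ to the coordinate $q$. Let
$\tau_n$ be translation by $n$, let $\tau$ be the unit translation in $q$, and let $p=[q\ge0]$. Then
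\begin{equation}\label{eq:projection}
[f=0,\ q=0]=(p-\tau p\tau^{-1})\,\phi_f\,(p-\tau p\tau^{-1}).
\end{equation}
Let $L$ be the group generated by the translations and these seven permutations $\phi_f$. It is nilpotent, since
taking a commutator with a translation lowers the degree of $f$. Hence $L$ is finitely presented, and the stabilizer
$L_0$ of $0\in\Lambda$ is finitely generated.

In the free product of the $\F$-algebras $\F[L]$, $\F[\Gamma]$ and $\F[p]$, define $e,e_i,d,e_P,e_*$ by the
right-hand side of \eqref{eq:projection}. Let $R_0$ be the quotient by the following relations:
\begin{itemize}
\item $\gamma\tau_n\gamma^{-1}=\tau_{\gamma n}$ for $\gamma\in\Gamma$ and $n\in\Lambda$;
\item $p\tau p=\tau p$ and $(1-p)\tau^{-1}(1-p)=\tau^{-1}(1-p)$, and $p$ commutes with $\tau_n$ when the last
coordinate of $n$ is zero;
\item $e^2=e$, $pe=e$, $p\tau^{-1}e=0$, and $ge=e$ for $g\in L_0\cup\Gamma$;
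\item $de_i=e$, $e_i$ commutes with $\tau_n$ for $n\in Y_i$, and $d$ commutes with $\tau_n$ for $n\in D$.
\end{itemize}
It is enough to impose them for generators of the groups involved, so $R_0$ is a finitely presented ring. They all hold
on $V$, which is therefore an $R_0$-module.

\begin{lemma}\label{lemma:R0}
The map $R_0e\to V$, $r\mapsto r\delta_0$, is an isomorphism of $R_0$-modules.
\end{lemma}

\begin{proof}
It sends $\tau_ne$ to $\delta_n$, so it suffices to show that the span of the elements $\tau_ne$ is a left ideal. For
$g\in L\cup\Gamma$, the relations give $g\tau_ne=\tau_{g(n)}e$. By induction on $|q|$, they also give
$p\tau^qe=\tau^qe$ for $q\ge0$ and $(1-p)\tau^qe=\tau^qe$ for $q<0$. Hence $p\tau_ne$ is $\tau_ne$ or $0$.
\end{proof}

Let $R_1$ be obtained from $R_0$ by freely adjoining three generators $b_1,b_2,b_3$. The group $\Gamma$ acts on $R_1$ by
the automorphisms $\alpha_\gamma$ which fix $R_0$ and send $b_i$ to $\gamma^{-1}b_i\gamma$. For $x\in\X$, extend the action
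of $R_0$ on $V$ to an action $\sigma_x$ of $R_1$ by
\[
\sigma_x(b_i)\delta_n=\beta_{y_i}(x)\delta_n .
\]
Then $\sigma_x\circ\alpha_\gamma=\sigma_{\gamma^{-1}x}$. For a closed $\Gamma$-invariant set $\Omega\subset\X$, let
$M_\Omega$ be the space of locally constant maps $\Omega\to V$. The ring $R_1$ acts on it pointwise through the $\sigma_x$,
and $\Gamma$ acts on it by $(\gamma u)(x)=u(\gamma^{-1}x)$. These actions satisfy $\gamma(ru)=\alpha_\gamma(r)(\gamma u)$.

\begin{proposition}\label{proposition:module}
Let $\Omega\subset\X$ be nonempty, effectively closed and $\Gamma$-invariant. There is a two-sided ideal $I\subset R_1$,
generated by finitely many $\alpha$-orbits, which annihilates $M_\Omega$ and for which $r\mapsto r\delta_0$ induces an
isomorphism
\[
R_1/\bigl(I+R_1(1-e)\bigr)\cong M_\Omega .
\]
\end{proposition}

\begin{proof}
The set
\[
\mathcal N=\{(y_1,y_2,y_3)\in Y^3\mid \beta_{y_3}=1+\beta_{y_1}\beta_{y_2}\text{ on }\Omega\}
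\]
is c.e. Let $a_0$ be a parameter for it in Theorem~\ref{theorem:dprm}. Multiplying $e_P$ by a conjugate of $e_*$ under a
translation, we get $e_\Omega\in R_0$ which acts on $V$ as $[P=0,\ a=a_0,\ q=0]$. Let $I$ be generated by the
$\alpha$-orbits of the following relations, which again amount to finitely many:
\begin{itemize}
\item[(i)] $b_i^2=b_i$, and $b_i$ commutes with $e_i$, with $d$, and with $\tau_n$ whenever the coordinate $y_i$ of $n$ is zero;
\item[(ii)] $db_1=db_2=db_3$;
\item[(iii)] $e_\Omega(1+b_1b_2+b_3)=0$.
\end{itemize}
They hold under $\sigma_x$ for every $x\in\Omega$. Since $\Omega$ is invariant, $I$ annihilates $M_\Omega$. From now on we
compute in $R=R_1/I$.

We first claim that $b_i$ commutes with $\tau_ne\tau_n^{-1}$ for every $n$. Let $m\in D$ have the same coordinate $y_i$ as $n$,
and let $m'$ be obtained from $m$ by setting this coordinate to zero. Then
\[
\tau_me\tau_m^{-1}=\tau_mde_i\tau_m^{-1}=d\,\tau_{m'}e_i\tau_{m'}^{-1}.
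\]
By (i), $b_i$ commutes with this element and with $\tau_{n-m}$. The claim follows.

Thus $\tau_n^{-1}b_i\tau_n$ commutes with $e$, and by (i) it depends only on $y_i$. So
$\iota_i(y_i):=\tau_n^{-1}b_i\tau_ne$ is an idempotent of $eRe$, and
\begin{equation}\label{eq:oracle}
b_i\tau_ne=\tau_n\iota_i(y_i).
\end{equation}
For $m\in D$, Lemma~\ref{lemma:R0} gives $d\tau_me=\tau_me$. Multiplying (ii) on the right by $\tau_me$, we conclude that
$\iota_1=\iota_2=\iota_3=:\iota$. Next, extend a given $(y_1,y_2,y_3)\in\mathcal N$ to a point $n$ with $P=0$, $a=a_0$ and $q=0$.
Then $e_\Omega\tau_ne=\tau_ne$, again by Lemma~\ref{lemma:R0}. Multiplying (iii) on the right by $\tau_ne$ and using
\eqref{eq:oracle}, we obtain
\begin{equation}\label{eq:nand}
\iota(y_3)=e+\iota(y_1)\iota(y_2)\qquad\text{for }(y_1,y_2,y_3)\in\mathcal N .
\end{equation}
If $\beta_{y'}=1+\beta_y$ on $\Omega$, then $(y',y',y)\in\mathcal N$, so $\iota(y)=e+\iota(y')$. Hence $\iota(y)$ depends only on
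$\beta_y|_\Omega$, and we may regard $\iota$ as a map $C(\Omega,\F)\to eRe$. It preserves complements, and then by
\eqref{eq:nand} it preserves products. In particular its values commute. Addition in a Boolean ring is expressed by
complements and products, so $\iota$ is a ring homomorphism with $\iota(1)=e$.

Define a linear map $j\colon M_\Omega\to Re$ by $j(f\delta_n)=\tau_n\iota(f)$ for $f\in C(\Omega,\F)$. It is $R_1$-linear by
Lemma~\ref{lemma:R0} and \eqref{eq:oracle}. It is surjective, because $j(\delta_0)=e$. It is injective, because
$j(f\delta_n)\delta_0=f\delta_n$. Since $Re\cong R/R(1-e)$, the proposition follows.
\end{proof}

\subsection{The groups $Q_\Omega$}
Put
\[
H=\St_4(R_1)\rtimes_\alpha\Gamma,\qquad Q_1=R_1^4\rtimes H .
\]
By Theorem~\ref{theorem:steinberg} and Lemma~\ref{lemma:affine}, $H$ has property $(\mathrm{T})$ and $Q_1$ is finitely presented.
Note that these two groups do not depend on $\Omega$. For $\Omega$ and $I$ as in Proposition~\ref{proposition:module}, we have
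the quotient
\[
Q_\Omega=M_\Omega^4\rtimes\bigl(\St_4(R_1/I)\rtimes\Gamma\bigr)
\]
of $Q_1$. The image of $u\in R_1^4$ is the restriction to $\Omega$ of the function
$u(x):=\sigma_x(u)\delta_0\in V^4$. We view representations of $Q_\Omega$ also as representations of $Q_1$.

\begin{corollary}\label{corollary:fp}
The group $Q_\Omega$ is infinite, perfect and finitely presented.
\end{corollary}

\begin{proof}
It is infinite because $M_\Omega$ is. It is perfect because $\Gamma$ and Steinberg groups are perfect and every vector with one
nonzero coordinate is a commutator. Let $r_1,\ldots,r_m$ represent the orbits that generate $I$. The normal closure in $Q_1$ of
$x_{12}(r_1),\ldots,x_{12}(r_m)$ and $(1-e,0,0,0)$ contains every $x_{ij}(r)$ with $r\in I$, and contains
$(I+R_1(1-e))^4$. By the presentation of Steinberg groups and Proposition~\ref{proposition:module}, it is the kernel of
$Q_1\to Q_\Omega$.
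\end{proof}

The next result is in the spirit of the description of characters of full groups by invariant measures; see for instance
\cite{DM}.

\begin{proposition}\label{proposition:closedset}
Let $\pi$ be a representation of $Q_\Omega$ without nonzero invariant vectors, and let $\xi$ be an $H$-fixed unit vector. Then
there is a random nonempty closed set $\Sigma\subset\Omega$, with $\Gamma$-invariant law, such that
\[
\langle\pi(uh)\xi,\xi\rangle=\mathbb{P}(u|_\Sigma=0)\qquad(u\in M_\Omega^4,\ h\in H).
\]
\end{proposition}

\begin{proof}
Put $U=M_\Omega^4$ and $\varphi(u)=\langle\pi(u)\xi,\xi\rangle$. By Bochner's theorem, $\varphi(u)=\mathbb{E}\chi(u)$ for a random
character $\chi$ of $U$ with $H$-invariant law. For a clopen set $C\subset\Omega$, let $U_C$ be the subgroup of maps supported in
$C$. Let $\Sigma$ be the complement of the union of all $C$ with $\chi|_{U_C}=1$. By compactness, $\chi|_{U_C}=1$ if and only if
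$C\cap\Sigma=\emptyset$. The projection of $\xi$ to the $U$-fixed vectors is fixed by $Q_\Omega$, hence is zero. Therefore
$\mathbb{P}(\chi=1)=0$, and $\Sigma$ is almost surely nonempty.

It remains to prove that $\varphi(u)=\mathbb{P}(\chi|_{U_C}=1)$, where $C$ is the support of $u$. The element
$\tau_m\iota(f)\tau_n^{-1}$ acts on $M_\Omega$ as $f$ times a matrix unit. Consequently, for every finite $E\subset\Lambda$, the
Steinberg group realizes all locally constant maps $\Omega\to\SL_{4|E|}(\F)$, acting on the coordinates in $E$. It follows that any
two elements of $U$ with the same support lie in one $H$-orbit, and so have the same value of $\varphi$.

Take a clopen partition of $C$ into $m$ pieces. Let $U'\subset U_C$ be the finite group of maps which are constant on each piece and take
values in $(\F^E)^4$. The proportion of elements of $U'$ whose support differs from $C$ is at most $m2^{-4|E|}$. We exhaust $U_C$ by an
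increasing sequence of such groups with $m2^{-4|E|}\to0$. Along this sequence,
\[
\mathbb{P}(\chi|_{U'}=1)=\frac1{|U'|}\sum_{u'\in U'}\varphi(u')
\]
converges both to $\mathbb{P}(\chi|_{U_C}=1)$ and to $\varphi(u)$.
\end{proof}

\section{From semicomputable numbers to spectral gaps}\label{section:gap}

We now choose $\Omega$. As in the work of M.~Hochman and T.~Meyerovitch \cite{HM} on entropies of shifts of finite type, a real
parameter will be encoded as the frequency of a symbol.

\subsection{A one-parameter family of representations}
The group $\Gamma$ is transitive on the reduction of $K$ modulo every $2^j$. So $K$ carries a unique invariant probability measure
$m_K$, which is ergodic. If $\sum_{i\ge0}z_i2^i$, with $z_i\in\{0,1\}$, is the first coordinate of $z\in K$, put
$\ell(z)=\sum_{i\ge1}z_i2^{-i}$. The function $\ell$ is continuous, and is uniformly distributed on $[0,1]$ under $m_K$.

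We say that $(z,\omega)\in\X$ is \textit{compatible} with $t\in[0,1]$ if, for all $\gamma\in\Gamma$,
\[
\ell(\gamma^{-1}z)<t\ \Rightarrow\ \omega(\gamma)=1,\qquad
\ell(\gamma^{-1}z)>t\ \Rightarrow\ \omega(\gamma)=0 .
\]
This relation is closed and $\Gamma$-invariant. For a nonempty effectively closed set $Z\subset[0,1]$, let $\Omega_Z$ be the set of points
compatible with some $t\in Z$. It is nonempty, closed and invariant. It is also effectively closed. Indeed, a clopen set $C$ misses $\Omega_Z$
exactly when $C\times[0,1]$ is covered by the pairs $(x,t)$ which are incompatible or have $t\notin Z$. These pairs form a c.e.\ union of basic
open sets, and one can search for a finite subcover.

For fixed $t$ and almost every $z$, exactly one point $x_t(z)=(z,\omega)$ is compatible with $t$. Let $\nu_t$ be the image of $m_K$ under $x_t$. It
is an ergodic invariant measure, and $\nu_t(C_0)=t$. If a clopen set $C$ involves only the coordinates $\omega(\gamma)$ with $\gamma$ in a finite
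set $E$, then
\[
|\nu_t(C)-\nu_{t'}(C)|\le|E|\,|t-t'|.
\]
Moreover, for large $j$, the residue of $z$ modulo $2^{j+1}$ decides whether $x_t(z)\in C$, outside a set of measure at most $2^{1-j}|E|$. Hence
$t\mapsto\nu_t(C)$ is a computable continuous function, uniformly in $C$.

The group $Q_1$ acts on $\X\times V^4$: the elements $u\in R_1^4$, $s\in\St_4(R_1)$ and $\gamma\in\Gamma$ send $(x,m)$ to
\[
(x,m+u(x)),\qquad(x,\sigma_x(s)m),\qquad(\gamma x,m),
\]
respectively. This action preserves the product of $\nu_t$ and counting measure. Let $\pi_t$ be the associated representation on $L^2$, and let
$\xi_t$ be the indicator function of $\X\times\{0\}$. For $g=uh$ with $u\in R_1^4$ and $h\in H$, we have
\[
\psi_t(g):=\langle\pi_t(g)\xi_t,\xi_t\rangle=\nu_t\{x\mid u(x)=0\}.
\]
The clopen set on the right can be computed from a word representing $g$. So $t\mapsto\psi_t(g)$ is a computable continuous function, uniformly in $g$.

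Each $\sigma_x(R_1)$ contains all matrix units, so $\St_4(R_1)$ is transitive on the infinite set $\{x\}\times(V^4\setminus\{0\})$. Together with the
ergodicity of $\nu_t$, this shows that the $H$-fixed vectors of $\pi_t$ are the multiples of $\xi_t$. Since $(1,0,0,0)\in R_1^4$ moves $\xi_t$, there is
no nonzero $Q_1$-fixed vector. If $t\in Z$, then $\nu_t$ is supported on $\Omega_Z$, and $\pi_t$ factors through $Q_{\Omega_Z}$.

\begin{lemma}\label{lemma:domination}
Let $\pi$ be a representation of $Q_{\Omega_Z}$ without nonzero invariant vectors, and let $\xi$ be an $H$-fixed unit vector. There is a Borel probability
measure $\mathfrak m$ on $Z$ such that
\[
0\le\langle\pi(g)\xi,\xi\rangle\le\int_Z\psi_t(g)\,d\mathfrak m(t)\qquad(g\in Q_1).
\]
\end{lemma}

\begin{proof}
Take $\Sigma$ from Proposition~\ref{proposition:closedset}. By compactness, there is a least $t\in Z$ which is compatible with some point of $\Sigma$. Let
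$\mathfrak m$ be its law. Let $\Sigma'\subset K$ be the nonempty closed set of first coordinates of the points of $\Sigma$ compatible with $t$. Select a random
$z\in\Sigma'$ by choosing its residues modulo $2,4,8,\ldots$ in turn, each uniformly among the residues which occur in $\Sigma'$ and extend the previous choice.

This procedure is $\Gamma$-equivariant. Hence the law of $(t,z)$ is invariant under $(t,z)\mapsto(t,\gamma z)$, and so equals $\mathfrak m\times m_K$. In particular,
$x_t(z)$ is almost surely defined, and it belongs to $\Sigma$. For $g=uh$ we get
\[
\mathbb{P}(u|_\Sigma=0)\le\mathbb{P}\bigl(u(x_t(z))=0\bigr)=\int_Z\psi_t(g)\,d\mathfrak m(t).\qedhere
\]
\end{proof}

\subsection{Prescribing the spectral gap}

\begin{theorem}\label{theorem:measure}
Let $c\in(0,1)$ be lower semicomputable. There are an infinite, perfect, finitely presented group $Q$ and a symmetric rational probability measure $\mu$ on $Q$ such that
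\[
\lambda(Q,\mu)=1-\rho(Q,\mu)=c .
\]
\end{theorem}

\begin{proof}
Put $\rho_0=1-c$ and $\epsilon=\rho_0/20$. Fix a rational number $t_1$ with $\rho_0/2\le1-t_1\le3\rho_0/4$. In any representation, let $\Pi$ denote the projection onto the
$H$-fixed vectors. Let $\eta$ be a power of the uniform measure on a finite symmetric generating set of $H$ containing $1$. By Lemma~\ref{lemma:averaging}, we can take the power
so large that $\|\pi(\eta)-\Pi\|\le\epsilon$ for all $\pi$.

Choose $n\in\Lambda$ whose coordinate $y_1$ satisfies $\beta_{y_1}=1_{C_0}$, and put $v=(\tau_n^{-1}b_1\tau_n,0,0,0)\in R_1^4$. This is an involution of $Q_1$, and $v(x)=0$ exactly
when $x\notin C_0$. Thus $\psi_t(v)=1-t$. We set
\[
\mu=\eta\,v\,\eta .
\]
This is a symmetric rational probability measure on $Q_1$, and it is fixed before $Z$ is chosen. We extend $\psi_t$ linearly to the group algebra.

We first study $F(t)=\|\pi_t(\mu)\|$ for $0\le t\le t_1$. In $\pi_t$, the projection $\Pi$ has rank one, and $\Pi\pi_t(v)\Pi=(1-t)\Pi$. Therefore
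\[
\pi_t(\mu)=(1-t)\Pi+B_t,\qquad\|B_t\|\le2\epsilon,\qquad 1-t\ge10\epsilon .
\]
By the min-max principle, the spectrum of $\pi_t(\mu)$ outside $[-2\epsilon,2\epsilon]$ consists of one simple eigenvalue. This eigenvalue is $F(t)$, and it lies within $2\epsilon$ of
$1-t$. A unit eigenvector $\zeta$ satisfies $F(t)(1-\Pi)\zeta=(1-\Pi)B_t\zeta$, so $\|(1-\Pi)\zeta\|\le1/4$. It follows that
\begin{equation}\label{eq:moments}
\tfrac12F(t)^{2m}\le\psi_t(\mu^{2m})\le F(t)^{2m}\qquad(m\ge1).
\end{equation}
Hence $F$ is the uniform limit of the continuous functions $\psi_t(\mu^{2m})^{1/2m}$, and is continuous. Since $\pi_0(v)=1$, we have $F(0)=1$, while
$F(t_1)\le3\rho_0/4+2\epsilon<\rho_0$. By the intermediate value theorem, $F$ takes the value $\rho_0$ on the set
\[
Z=\{t\in[0,t_1]\mid F(t)\le\rho_0\}.
\]
By \eqref{eq:moments}, a point $t\le t_1$ lies outside $Z$ if and only if $\psi_t(\mu^{2m})>r^{2m}$ for some $m$ and some rational $r>\rho_0$. These rational numbers form a c.e.\ set,
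because $c$ is lower semicomputable. Thus $Z$ is effectively closed.

Let $Q=Q_{\Omega_Z}$, and denote the image of $\mu$ again by $\mu$. By Corollary~\ref{corollary:fp}, $Q$ is infinite, perfect and finitely presented. Taking $\pi_t$ with $t\in Z$ and
$F(t)=\rho_0$, we see that $\lambda(Q,\mu)\le c$. It remains to prove that $\rho(Q,\mu)\le\rho_0$.

Let $\pi$ be a representation of $Q$ without nonzero invariant vectors. For an $H$-fixed unit vector $\xi$, Lemma~\ref{lemma:domination} and \eqref{eq:moments} give
$\langle\pi(\mu)^{2m}\xi,\xi\rangle\le\rho_0^{2m}$ for all $m$. So the spectral measure of $\xi$ is supported in $[-\rho_0,\rho_0]$. Let $\mathcal L$ be the spectral subspace of $\pi(\mu)$
for the complement of this interval. We have shown that $\Pi\mathcal L=0$. Then every $\zeta\in\mathcal L$ satisfies
\[
\rho_0\|\zeta\|\le\|\pi(\mu)\zeta\|\le\|\pi(\eta)\zeta\|\le\epsilon\|\zeta\|.
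\]
Hence $\mathcal L=0$, that is, $\|\pi(\mu)\|\le\rho_0$.
\end{proof}

\section{From spectral gaps to Kazhdan constants of hyperbolic groups}\label{section:hyperbolic}

The spectral gap is an average over the generators, while the Kazhdan constant is a maximum. We make the two agree by passing to a direct power, in which each single generator has
empirical distribution $\mu$.

\begin{proposition}\label{proposition:power}
Let $Q$, $\mu$ and $c$ be as in Theorem~$\ref{theorem:measure}$. There are $m$ and a finite symmetric generating set $T$ of $Q^m$ such that
\[
1-\rho(Q^m,\mu_T)=\kappa(Q^m,T)^2/2=c .
\]
\end{proposition}

\begin{proof}
Let $A$ be the support of $\mu$, and put $\rho_0=1-c$. By Lemma~\ref{lemma:averaging}, $Q$ has property $(\mathrm{T})$ and is generated by $A^{-1}A$. For a common multiple $m$ of the
denominators of $\mu$, let $T\subset A^m$ be the set of tuples in which each $g\in A$ occurs exactly $m\mu(g)$ times. It is symmetric. As $m\to\infty$, the joint law under $\mu_T$ of any fixed
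number of distinct coordinates tends to a power of $\mu$. We claim that $\rho(Q^m,\mu_T)\le\rho_0$ for large $m$.

Put $b=\max\{3,|A|\}$, and call a tuple in $A^b$ \textit{full} if every element of $A$ occurs in it. Let $O$ be the set of rearrangements of a full tuple, and let $G_0\le Q^b$ be generated by
$O^{-1}O$. Exchanging two entries shows that $G_0$ contains, for each $g\in A^{-1}A$, the tuple with $g$ and $g^{-1}$ in any two given places and $1$ elsewhere. So $G_0$ projects onto each factor,
and meets each factor in a normal subgroup. The identity
\[
[(g,g^{-1},1),(g',1,g'^{-1})]=([g,g'],1,1)
\]
shows that this normal subgroup contains $[Q,Q]=Q$. Thus $G_0=Q^b$. There are finitely many sets $O$, so Lemma~\ref{lemma:averaging} gives $\theta<1$ with $\rho(Q^b,\mu_O)\le\theta$ for all of them. Let
$p_0>0$ be the $\mu^{\otimes b}$-measure of the full tuples, and fix $l$ with $(1-p_0+p_0\theta)^l<\rho_0$.

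A representation of $Q^m$ without nonzero invariant vectors is a direct sum of pieces indexed by the nonempty sets $J\subset\{1,\ldots,m\}$. On the piece $\pi$ indexed by $J$, the factors outside $J$ act
trivially, and each factor in $J$ has no nonzero fixed vector. We distinguish three cases; all error terms are independent of $\pi$ and $J$.
\begin{itemize}
\item If $|J|=1$, then $\|\pi(\mu_T)\|\le\rho_0$, because each coordinate has law $\mu$.
\item If $2\le|J|<bl$, then $\|\pi(\mu_T)\|\le\rho_0^2+o(1)$.
\item If $|J|\ge bl$, choose $l$ disjoint blocks of size $b$ in $J$. Condition on the entries outside the blocks and on the multiset of entries of each block. The arrangements of the blocks are then independent and
uniform, and each full block contributes a factor of norm at most $\theta$. Hence $\|\pi(\mu_T)\|\le(1-p_0+p_0\theta)^l+o(1)$.
\end{itemize}
This proves the claim. By Lemma~\ref{lemma:averaging}, $T$ generates $Q^m$.

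Now let $\pi$ be a representation of $Q$ without nonzero invariant vectors, and let $\xi$ be a unit vector. Let $\tilde\pi$ be the direct sum of the pull-backs of $\pi$ under the $m$ projections $Q^m\to Q$, and put
$\tilde\xi=m^{-1/2}(\xi,\ldots,\xi)$. Then
\[
\langle\tilde\pi(g)\tilde\xi,\tilde\xi\rangle=\langle\pi(\mu)\xi,\xi\rangle\qquad\text{for every }g\in T.
\]
Hence $\kappa(Q^m,T)^2/2\le\lambda(Q,\mu)=c$. The claim and \eqref{eq:basic} give the required equalities.
\end{proof}

The last ingredient is the Rips construction with a Kazhdan kernel.

\begin{theorem}[Ollivier--Wise, Theorem~1.1 and Section~3 in \cite{OW}]\label{theorem:rips}
Every finitely presented group is isomorphic to $G/N$, where $G$ is a torsion-free hyperbolic group and $N$ is a nontrivial normal subgroup with property $(\mathrm{T})$.
\end{theorem}

We can now prove the implication $(\ref{cond:lsc})\Rightarrow(\ref{cond:hyp})$ of Theorem~\ref{theorem:main}. For $c=0$, take a free group of rank two. For $c>0$, take $Q^m$ and $T$ from
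Proposition~\ref{proposition:power}, and write $Q^m=G/N$ as in Theorem~\ref{theorem:rips}. The group $N$ is infinite and Kazhdan, so $G$ is non-elementary. Nontrivial elements of $G$ have infinite cyclic centralizers. In
particular these centralizers have infinite index, and an element of $G$ has at most one square root.

For a finite set $A\subset N$, let $\rho'(A)$ be the supremum of $\|\pi(\mu_A)\|$ over the representations of $G$ without nonzero $N$-fixed vectors. Let $B$ be a finite generating set of $N$ containing $1$. By
Lemma~\ref{lemma:averaging}, $\rho'(B)<1$. Given $A$, the elements $g\in G$ with $A^{-1}A\cap gBB^{-1}g^{-1}\ne\{1\}$ form finitely many cosets of centralizers of nontrivial elements. They do not cover $G$, since no group is a
finite union of cosets of subgroups of infinite index \cite{Neumann}. For any other $g$, the products in $A'=AgBg^{-1}\subset N$ are distinct. Then $\mu_{A'}=\mu_A\,g\mu_Bg^{-1}$, and $\rho'(A')\le\rho'(A)\rho'(B)$. By iteration, we
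find a finite set $A\subset N$ with $\rho'(A)\le1-c$.

Next choose lifts $\tilde t\in G$ of the elements $t\in T$, one at a time, so that the $2|T|$ sets $A\tilde t$ and $(A\tilde t)^{-1}$ are pairwise disjoint. This is possible because each $t$ has infinitely many lifts, of which only
finitely many are excluded. Indeed, this is clear for the requirement of avoiding the earlier sets. If $a\tilde t=(a'\tilde t)^{-1}$ with $a,a'\in A$, then $(a\tilde t)^2=aa'^{-1}$, and this determines $\tilde t$. Put
\[
S=\bigsqcup_{t\in T}\bigl(A\tilde t\sqcup(A\tilde t)^{-1}\bigr).
\]

Let $\pi$ be a representation of $G$ without nonzero invariant vectors. As $N$ is normal, the space of $N$-fixed vectors and its orthogonal complement are $G$-invariant. On the former, $\mu_S$ acts as $\mu_T$. On the latter, it has norm at
most $\rho'(A)$. Hence $\rho(G,\mu_S)\le1-c$, and $S$ generates $G$ by Lemma~\ref{lemma:averaging}. On the other hand, $S$ maps onto $T$, so $\kappa(G,S)\le\kappa(Q^m,T)$. By \eqref{eq:basic},
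\[
c\le1-\rho(G,\mu_S)\le\lambda(G,S)\le\kappa(G,S)^2/2\le c .
\]
This completes the proof of Theorem~\ref{theorem:main}.
\qed

\section{Remarks}

\subsection*{Semidefinite programming}
By Section~\ref{section:lsc}, sum of squares certificates give lower bounds converging to $\lambda(G,S)$ for every finitely presented group. Corollary~\ref{corollary:main} shows that the rate of convergence need not admit a computable bound, even
for one fixed hyperbolic group with one fixed generating set. The same is true of any other algorithm producing such bounds.

\subsection*{Norms in the full group $\mathrm{C}^*$-algebra}
Let $(G,S)$ be the pair constructed above for a non-computable $c$, and put $\rho_0=1-c$. The spectrum of $\mu_S$ in $\mathrm{C}^*(G)$ contains $\rho_0$ and lies in $[-\rho_0,\rho_0]\cup\{1\}$. For large $n$, the even polynomial $f(s)=s^{2n}(1-s^2)$ is
increasing on $[0,\rho_0]$. So the element $|S|^{2n+2}f(\mu_S)\in\Z[G]$ has norm $|S|^{2n+2}f(\rho_0)$ in $\mathrm{C}^*(G)$, which is not computable. As recalled in the introduction, its reduced norm is computable.

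\subsection*{Specific groups}
Our generating sets are large and depend on $c$. The theorem does not decide whether the Kazhdan constant of $\SL_3(\Z)$ with respect to the elementary matrices is computable. Nor does it answer the question of Fritz--Netzer--Thom \cite{FNT} on the
computability of the norm of $\mathrm{C}^*(\SL_3(\Z))$.

\end{document}
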